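\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\defini}{\textbf}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\lr}{\leftrightarrow}
\setlist{noitemsep}

\title{A one-ended Cayley graph with no uniqueness phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Benjamini and Schramm asked whether every transitive graph with one end satisfies $p_u<1$. We show that the answer is negative. We construct a residually finite, one-ended group, generated by three involutions, such that Bernoulli percolation on any of its Cayley graphs has infinitely many infinite clusters for every $p\in(p_c,1)$. The same holds on every quasi-transitive graph quasi-isometric to this group, for bond and for site percolation.

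The group is the limit of a sequence of quotients, all of them virtually free. We control connection probabilities along this sequence by lifting the exploration of clusters to the covering graph, and by paying for the failures of the lift with a weak enhancement. This runs the method of Martineau and Severo in the opposite direction.
\end{abstract}

\section{Introduction}

Keep each edge of a graph $\G$ with probability $p$, independently of the other edges, and call \defini{clusters} the connected components of what remains. This is Bernoulli percolation, which goes back to Broadbent and Hammersley \cite{BH}; see \cite{LP} for an account. Suppose that $\G$ is \defini{quasi-transitive}, that is, its automorphism group has finitely many orbits of vertices. Then the number of infinite clusters is almost surely constant and belongs to $\{0,1,\infty\}$. It is $0$ below the \defini{critical parameter} $p_c(\G)$, it is $1$ above the \defini{uniqueness parameter} $p_u(\G)$, and it is infinite in between \cite{NS,HPS,Sch}.

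In 1996, Benjamini and Schramm \cite{BS} asked which geometric features of $\G$ decide whether each of these phases is really present. For the existence of infinite clusters, the answer is known: one has $p_c<1$ as soon as the growth of $\G$ is superlinear \cite{DGRSY}. For uniqueness, there is an obvious obstruction. If $\G$ has more than one end, then one can go far away while passing through many finite cuts of bounded size, and one of them is likely to be closed. This forces $p_u=1$. Question~3 of \cite{BS} asks whether this obstruction is the only one.

\begin{question}[Benjamini--Schramm]\label{q:bs}
Does every transitive graph with one end satisfy $p_u<1$?
\end{question}

The answer is yes for many families. Babson and Benjamini \cite{BB} proved it for Cayley graphs of finitely presented groups; see also \cite{Timar}. It is also yes for products of two infinite graphs \cite{HPS}, for planar graphs \cite{BSplane}, and for Kazhdan groups and a class of wreath products \cite{LS}. For amenable graphs, it follows from \cite{BK} and \cite{DGRSY}. We are not aware of any earlier negative result, even among quasi-transitive graphs.

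We answer Question~\ref{q:bs} in the negative, with a $3$-regular Cayley graph: see Theorem~\ref{thm:main} and Corollary~\ref{coro:answer}. Our group is the limit of a sequence of quotients $\Gamma_1\to\Gamma_2\to\cdots$. Each $\Gamma_n$ has finite cuts, which make some connections unlikely even when $p$ is close to $1$. Each of these cuts is destroyed later on, so that the limit has one end. The difficulty is to destroy them without helping percolation much.

To do so, we borrow the strategy by which Martineau and Severo \cite{MS} proved that $p_c$ is strictly monotone under covering maps. They lift the exploration of a cluster from the quotient to the cover, as in \cite{BS}, and they record the difference between the two graphs as an enhancement in the sense of Aizenman and Grimmett \cite{AG}. In their work, the cover dominates an enhancement of the quotient. Here, it is the quotient that is dominated by an enhancement of the cover, and this enhancement is weak enough to be absorbed by a small increase of $p$ (Proposition~\ref{prop:lift}). As in the later proof of their theorem given in \cite{MPR}, we use couplings and no differential inequality.

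Let us mention three other sources. The way we pass from $\Gamma_n$ to $\Gamma_{n+1}$, by enlarging an edge group and then taking a quotient of a vertex group, is an instance of Dunwoody's folding sequences \cite{Dun1,Dun2}; similar limits of amalgams appear in \cite{Min}. Describing percolation on a tree-like graph by random partitions of its cuts is an idea found in \cite{Spa}. Finally, intersections of clusters with subgroups, and their relevance to $p_u$, are studied in \cite{HP}.

\section{Definitions and results}

\paragraph{Convention} Graphs are simple, connected and locally finite. If $S$ is a finite generating set of a group $\Gamma$, the associated \defini{Cayley graph} has vertex set $\Gamma$ and edges $\{g,g\sigma\}$, with $g\in\Gamma$ and $\sigma\in S\setminus\{1\}$. The group acts on it by left multiplication, and all cosets below are left cosets. A graph has \defini{one end} if removing any finite set of vertices leaves exactly one infinite component. Percolation means bond percolation unless stated otherwise. We write $\Pp_p$ for its law, and $X\lr Y$ for the event that an open path joins the sets $X$ and $Y$. We set $\tau^{\G}_p(x,y):=\Pp_p[x\lr y]$.

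\medskip

A group is \defini{locally finite} if all its finitely generated subgroups are finite. It is \defini{residually finite} if every nontrivial element survives in some finite quotient.

\begin{theorem}\label{thm:main}
There are a group $\Gamma$ generated by three distinct involutions $a,b,c$, and elements $z_1,z_2,\dots$ of $\Gamma$, such that the Cayley graph $\G$ of $(\Gamma,\{a,b,c\})$ has the following properties:
\begin{enumerate}
\item $\G$ has one end,
\item for every $k\ge1$ and every $p\le 1-2^{1-k}$, one has $\tau^{\G}_p(1,z_k)\le 1/k$.
\end{enumerate}
Moreover, $\Gamma$ can be taken to be residually finite, and to be an amalgamated product of two locally finite groups over an infinite subgroup. There are continuum many pairwise non-isomorphic groups with all these properties.
\end{theorem}

When the infinite cluster is unique, connection probabilities are bounded away from $0$. Theorem~\ref{thm:main} thus answers Question~\ref{q:bs}, and the answer does not depend on the generating set.

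\begin{coro}\label{coro:answer}
Let $\X$ be a quasi-transitive graph that is quasi-isometric to the graph $\G$ of Theorem~\ref{thm:main}, for instance any Cayley graph of $\Gamma$. Then $\X$ has one end and, for both bond and site percolation,
\[
p_c(\X)<p_u(\X)=1.
\]
For every $p\in(p_c(\X),1)$, there are almost surely infinitely many infinite clusters.
\end{coro}

The same graph has unusual low-temperature behaviour for the random-cluster and Ising models, whose definitions can be found in \cite{Gri}.

\begin{coro}\label{coro:ising}
Let $\G$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item For every $p<1$ and every cluster weight at least $1$, neither the free nor the wired random-cluster measure on $\G$ has almost surely a unique infinite cluster.
\item The Ising model on $\G$ has $\beta_c<\infty$, but there is no $\beta\in(\beta_c,\infty)$ at which the free Gibbs state is a mixture of the plus and minus states.
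\end{enumerate}
\end{coro}

\paragraph{Structure of the paper} Section~\ref{sec:features} comments on the example and lists two questions. Section~\ref{sec:main} builds the group and proves Theorem~\ref{thm:main}, assuming Propositions~\ref{prop:lift} and~\ref{prop:cycle}. These are proved in Sections~\ref{sec:lift} and~\ref{sec:cycle}. The corollaries are derived in Section~\ref{sec:coro}.

\section{On the features of our example}\label{sec:features}

Several features of $\G$ are forced. Its degree cannot be lowered, as the only infinite transitive graph of degree $2$ is the line. By the results recalled in the introduction, $\Gamma$ must be nonamenable and infinitely presented, and it cannot have property~(T).

On the other hand, $\Gamma$ is generated by two amenable subgroups with infinite intersection, so it has fixed price $1$ by Gaboriau's criteria \cite{Gab}. In particular, its first $\ell^2$-Betti number vanishes. Adding either of these conditions to Question~\ref{q:bs}, or adding residual finiteness, therefore does not change the answer.

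Our proof that $\Gamma$ has one end uses finite subgroups of unbounded order. We do not know whether this can be avoided.

\begin{question}
Does every Cayley graph of a one-ended torsion-free group satisfy $p_u<1$?
\end{question}

Although $\Gamma$ does not split over a finite subgroup, it does split over a locally finite one. This suggests another way to amend Question~\ref{q:bs}.

\begin{question}
Let $\Lambda$ be an infinite finitely generated group that fixes a point whenever it acts on a tree. Do its Cayley graphs satisfy $p_u<1$?
\end{question}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\paragraph{Notation} A \defini{marked amalgam} is an amalgamated product $\Lambda=A*_HB$ with $H$ finite, together with a generating set $\{a,b,c\}$ made of three distinct involutions, and a partition $\{a,b,c\}=S_A\sqcup S_B$ with $S_A\subset A$ and $S_B\subset B$. We do not require $S_A$ to generate $A$, or $S_B$ to generate $B$. Percolation on $\Lambda$ means percolation on the associated $3$-regular Cayley graph, and we write $\tau_p^\Lambda$ for its connection probabilities.

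Let $\phi:A\to A'$ be a surjective homomorphism that is injective on $H\cup S_A$. Identifying this set with its image, we get a new marked amalgam $A'*_HB$, which is a quotient of $\Lambda$.

The \defini{Bass--Serre tree} $T$ of $\Lambda$ has the cosets $gA$ and $gB$ as vertices, and the coset $gH$ is an edge joining $gA$ to $gB$. That $T$ is a tree is \cite[I.4.1]{Serre}. We say that the edge $\{g,g\sigma\}$ of the Cayley graph \defini{lies over} $gA$ if $\sigma\in S_A$, and over $gB$ if $\sigma\in S_B$. An edge lying over a vertex $v$ of $T$ has both its endpoints in the coset $v$.

\begin{lemma}\label{lem:tree}
Let $e$ be an edge of $T$, and let $v_1,v_2$ be vertices in different components of $T\setminus e$.
\begin{enumerate}[label=(\roman*)]
\item As subsets of $\Lambda$, one has $v_1\cap v_2\subset e$.
\item Every path of the Cayley graph from $v_1$ to $v_2$ meets the coset $e$.
\item If $x$ and $y$ are consecutive visits of a path to a vertex $v$ of $T$, then either the path goes from $x$ to $y$ by one edge lying over $v$, or $xH=yH$.
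\end{enumerate}
\end{lemma}

\begin{proof}
An element $g$ belongs to exactly two vertices of $T$, namely the endpoints of $gH$. This gives (i). Let $U_1$ and $U_2$ be the unions of the cosets forming the two components of $T\setminus e$. Every edge of the Cayley graph is contained in $U_1$ or in $U_2$, and $U_1\cap U_2=e$ by (i). This gives (ii).

For (iii), suppose that the edge by which the path leaves $x$ does not lie over $v$. It then lies over the other endpoint $v'$ of $xH$, so that the next vertex of the path belongs to $v'$. By (ii), the path meets $xH$ between that vertex and $y$, both included. As $xH\subset v$, this can only happen at $y$.
\end{proof}

Say that a subgroup $L$ of $\Lambda$ is \defini{subcritical at $p$} if, $\Pp_p$-almost surely, every cluster has finite intersection with $L$. This implies that $L$ is subcritical at all smaller parameters. Infinite clusters are of course allowed.

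The proof rests on two propositions. The first one states that a subcritical factor can be replaced by a large quotient at almost no cost.

\begin{prop}\label{prop:lift}
Let $\Lambda=A*_HB$ be a marked amalgam and let $0<p<q<1$. Assume that $A$ is subcritical at $q$. Then there is a finite set $W\subset A$, containing $H\cup S_A$, with the following property. If $\phi:A\to A'$ is a surjective homomorphism that is injective on $W$, and if $\Lambda':=A'*_HB$, then
\[
\forall h\in H,\qquad \tau^{\Lambda'}_p(1,h)\le\tau^{\Lambda}_q(1,h).
\]
\end{prop}

The second one produces subcritical subgroups at parameters as close to $1$ as we wish. Let $D_m:=\langle s,t\mid s^2,t^2,(st)^m\rangle$ be the dihedral group of order $2m$. If $m$ is even, then $(st)^{m/2}$ is a central involution.

\begin{prop}\label{prop:cycle}
Let $\Lambda=A*_HB$ be a marked amalgam with $A$ and $B$ finite, and let $m\ge4$ be even. Let $z$ be a central involution of $A$. Let $\psi:A\to D_m$ be a homomorphism whose kernel has at most $K$ elements, and such that
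\[
\psi(S_A)\subset\{1,s\},\qquad \psi(H)\subset\{1,t\},\qquad \psi(z)=(st)^{m/2}.
\]
For $p<1$, set $\kappa:=2\big(1-(1-p)^{3K}\big)^{m/2}$. Then $\tau_p^\Lambda(1,z)\le\kappa$. If furthermore $\kappa|B|<1$, then the subgroup $\langle B,z\rangle$ is subcritical at $p$.
\end{prop}

We now take these two statements for granted and construct the group. For $1\le k\le n$, set
\[
p_{k,n}:=1-2^{1-k}+2^{-n}\in(0,1).
\]
For fixed $k$, this decreases strictly to $1-2^{1-k}$ as $n$ goes to infinity. Besides, one has $p_{k,n}\le p_{n,n}=1-2^{-n}$.

\paragraph{Structure of the construction} At the end of Step $n\ge1$, we will have a marked amalgam of finite groups
\[
\Gamma_n=A_{n-1}*_{H_{n-1}}A_n .
\]
The generator $a$ is assigned to the factor of even index, and $b,c$ to the factor of odd index. We will also have a central involution $z_n$ of $A_n$ that is not in $H_{n-1}$. We set
\[
H_n:=H_{n-1}\times\langle z_n\rangle\le A_n,\qquad L_n:=\langle A_{n-1},z_n\rangle\le\Gamma_n .
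\]
By associativity of amalgamated products,
\begin{equation}\label{eq:assoc}
L_n=A_{n-1}*_{H_{n-1}}H_n\qquad\text{and}\qquad \Gamma_n=L_n*_{H_n}A_n .
\end{equation}
The second decomposition is again a marked amalgam, the generators assigned to $A_{n-1}$ being now assigned to $L_n$. The following conditions will hold.
\begin{enumerate}[label=(\Alph*)]
\item For $j\in\{n-1,n\}$, there is a surjective homomorphism $\epsilon_j:A_j\to\Z/2\Z$ that vanishes on $H_j$.
\item The subgroup $L_n$ of $\Gamma_n$ is subcritical at $p_{n,n}$.
\item For every $k\le n$, one has $z_k\in H_n$ and $\tau^{\Gamma_n}_{p_{k,n}}(1,z_k)\le1/k$.
\end{enumerate}
Finally, we will keep track of a homomorphism $\rho_{n-1}$ from $\Gamma_n$ to a finite group.

\paragraph{Step 1} Take $A_0:=\langle a\mid a^2\rangle$, $H_0:=\{1\}$, $A_1:=\langle b,c\mid b^2,c^2,(bc)^4\rangle$ and $z_1:=(bc)^2$. Let $\rho_0$ be trivial. Condition (A) holds with $\epsilon_0(a)=\epsilon_1(b)=1$ and $\epsilon_1(c)=0$. Condition (C) is trivial. For (B), note that $p_{1,1}=1/2$. In a $3$-regular graph, the exploration of a cluster at this parameter is dominated by a branching process in which every individual but the root has a $\mathsf{Bin}(2,1/2)$ number of children. All clusters are thus finite.

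\paragraph{Step $n+1$} Assume that Step $n$ has been performed.

\begin{enumerate}[itemsep=4pt]
\item By (B), we may apply Proposition~\ref{prop:lift} to $\Gamma_n=L_n*_{H_n}A_n$, with $(p,q)=(p_{k,n+1},p_{k,n})$, for each $k\le n$. Let $W\subset L_n$ be the union of the $n$ resulting sets and of $A_{n-1}$. It contains $H_n$.

\item An amalgam of finite groups is virtually free \cite[II.2.6]{Serre}, hence residually finite. So we can choose a finite quotient $\rho_n:\Gamma_n\to Q_n$ that is injective on the union of $W$ and the ball of radius $n$ around $1$, and such that $\ker\rho_n\subset\ker\rho_{n-1}$.

\item Choose a multiple $m$ of $4|Q_n|$ that is large enough for
\begin{equation}\label{eq:m}
2\Big(1-(1-p_{n+1,n+1})^{3|Q_n|}\Big)^{m/2}<\min\Big(\frac1{n+1},\frac1{|A_n|}\Big).
\end{equation}

\item Define $\psi:L_n\to D_m$ by $\psi(g):=s^{\epsilon_{n-1}(g)}$ for $g\in A_{n-1}$, and $\psi(hz_n^i):=t^i$ for $h\in H_{n-1}$ and $i\in\{0,1\}$. Both formulas are trivial on $H_{n-1}$, so they define a homomorphism by \eqref{eq:assoc}. Set
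\[
\phi:=(\rho_n,\psi):L_n\to Q_n\times D_m,\qquad A_{n+1}:=\phi(L_n).
\]
Since $\phi$ is injective on $W$, we may regard $A_{n-1}$ and $H_n$ as subgroups of $A_{n+1}$. Let $\Gamma_{n+1}:=A_{n+1}*_{H_n}A_n$, which is a quotient of $\Gamma_n$. We still write $\psi$ for the second coordinate on $A_{n+1}$.

\item Pick $g\in A_{n-1}$ with $\epsilon_{n-1}(g)=1$, and let $w:=gz_n$, so that $\psi(w)=st$. As $|Q_n|$ divides $m/2$, we have
\[
z_{n+1}:=\phi\big(w^{m/2}\big)=\big(1,(st)^{m/2}\big).
\]
This is a central involution of $A_{n+1}$. It is not in $H_n$, because $\psi(H_n)\subset\{1,t\}$.

\item The first coordinate on $A_{n+1}$ and the restriction of $\rho_n$ to $A_n$ agree on $H_n$. Hence $\rho_n$ factors through $\Gamma_{n+1}$, and we keep the same name for the induced map.
\end{enumerate}

Let us check the three conditions. Let $\epsilon_{n+1}$ be $\psi$ followed by the homomorphism $D_m\to\Z/2\Z$ that sends $s$ to $1$ and $t$ to $0$. It is surjective and it vanishes on $H_n$. It vanishes on $z_{n+1}$ as $m/2$ is even. This gives (A).

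For $k\le n$, we have $z_k\in H_n$, and the choice of $W$ gives
\[
\tau^{\Gamma_{n+1}}_{p_{k,n+1}}(1,z_k)\le\tau^{\Gamma_n}_{p_{k,n}}(1,z_k)\le1/k .
\]
Next, we apply Proposition~\ref{prop:cycle} with $A=A_{n+1}$, $B=A_n$, $H=H_n$, $z=z_{n+1}$, $K=|Q_n|$ and $p=p_{n+1,n+1}$. The generators assigned to $A_{n+1}$ belong to $A_{n-1}$, so $\psi$ does map them into $\{1,s\}$. By \eqref{eq:m}, we get the remaining case $k=n+1$ of (C). We also get that $L_{n+1}=\langle A_n,z_{n+1}\rangle$ is subcritical at $p_{n+1,n+1}$, which is (B).

\paragraph{Step $\infty$} Let $\Gamma$ be the direct limit of $\Gamma_1\to\Gamma_2\to\cdots$. In other words, a word in $a,b,c$ is trivial in $\Gamma$ if and only if it is trivial in some $\Gamma_n$. The map $\Gamma_n\to\Gamma_{n+1}$ is the identity on $A_n$, and it is the inclusion into $A_{n+1}$ on $A_{n-1}$. Consequently, every $A_n$ embeds in $\Gamma$. The kernels of the maps $\rho_n$ are nested, so each of these maps factors through all the $\Gamma_j$ with $j\geq n$, hence through $\Gamma$. It follows that the ball of radius $n$ of $\Gamma_n$ injects into $\Gamma$. In particular, $a,b,c$ are distinct involutions of $\Gamma$.

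\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma$ be as above, and let $\G$ be its Cayley graph.

\smallskip\noindent\emph{One end.} The group $\Gamma$ is infinite, as it contains $H_n$, which has order $2^n$. Suppose that it has more than one end. By Stallings' theorem \cite{Sta}, it then acts on a tree without inversions and without a fixed vertex, with a single orbit of edges and finite edge stabilisers. Choose $n$ such that $2^n$ exceeds the order of these stabilisers. A finite group acting on a tree without inversions fixes a non-empty subtree. As $H_n$ fixes no edge, it fixes exactly one vertex $v$. The finite groups $A_n$ and $A_{n+1}$ contain $H_n$, so the vertex that each of them fixes must be $v$. But these two groups generate $\Gamma$, so that $\Gamma$ fixes $v$, a contradiction.

\smallskip\noindent\emph{Connection probabilities.} Let $p\le1-2^{1-k}$, and let $R$ be large enough for the ball of radius $R$ of $\G$ to contain $z_k$. For large $n$, the map $\Gamma_n\to\Gamma$ induces a graph isomorphism between the balls of radius $R$, and this isomorphism sends $z_k$ to $z_k$. Since $p\le p_{k,n}$, Condition (C) yields
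\[
\Pp_p\big[1\lr z_k\text{ within the ball of radius $R$ of }\G\big]\le\tau^{\Gamma_n}_{p_{k,n}}(1,z_k)\le 1/k .
\]
Letting $R$ go to infinity gives $\tau_p^{\G}(1,z_k)\le1/k$.

\smallskip\noindent\emph{Algebraic properties.} A nontrivial element of $\Gamma$ of length at most $n$ survives under $\rho_n$, so $\Gamma$ is residually finite. Let $A_{\mathrm{even}}:=\bigcup_jA_{2j}$, $A_{\mathrm{odd}}:=\bigcup_jA_{2j+1}$ and $H_\infty:=\bigcup_jH_j$. These groups are infinite and locally finite. Direct limits commute with amalgamated products, so $\Gamma=A_{\mathrm{even}}*_{H_\infty}A_{\mathrm{odd}}$.

Finally, at each step there are at least two admissible values of $m$. The element $\phi(w)$ has order $m$ in $A_{n+1}$, hence in $\Gamma$. So if two runs of the construction first differ by their choice of $m$ at Step $n+1$, then some word in $a,b,c$ has different orders in the two limits. This produces continuum many groups with a marked generating triple. A countable group has only countably many generating triples, so there are continuum many isomorphism classes.
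\end{proof}

\section{Proof of Proposition~\ref{prop:lift}}\label{sec:lift}

A connection between two points of $H$ in $\Lambda'$ may use the new cycles of a coset of $A'$ that is arbitrarily far away, and there are exponentially many such cosets. Rather than adding up the resulting errors, we absorb each of them on the spot, by means of an enhancement.

\paragraph{The enhancement} Let $\delta\in(0,1)$. In the \defini{$(p,\delta)$-model} on $\Lambda$, edges are open with probability $p$ and every coset $gH$ is \defini{wired} with probability $\delta$, all independently. Paths may use open edges, and may jump between any two points of a wired coset.

\begin{lemma}\label{lem:sprinkle}
There is some $\delta>0$ for which the $(p,\delta)$-model can be coupled with $q$-percolation on $\Lambda$ in such a way that any two vertices connected in the former are connected in the latter.
\end{lemma}

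\begin{proof}
As in \cite{MS}, we give each edge several independent chances of being open. Let $F$ be the edge set of a finite connected subgraph that contains $H$ and has at least one edge. Choose a representative $g$ of each coset $gH$. An edge belongs to at most $2|F|$ of the translates $gF$. Pick $u\in(0,1)$ with $(1-p)(1-u)^{2|F|}\ge1-q$.

Take a $p$-percolation and, independently, toss a coin of success probability $u$ for each pair made of a coset $gH$ and an edge of $gF$. Declare a coset to be wired if all its coins succeed. This is the $(p,\delta)$-model with $\delta:=u^{|F|}$. Now retain the edges that are $p$-open or carry a successful coin. Edges are retained independently, each with probability at most $q$, and every wired coset is connected by retained edges.
\end{proof}

Fix $\delta$ as in Lemma~\ref{lem:sprinkle}, and set
\[
\eta:=\delta(1-p)^{3|H|}.
\]
As $A$ is subcritical at $q$ and $H$ is finite, there is a finite union of cosets of $H$, say $W_0$, such that $H\subset W_0\subset A$ and
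\begin{equation}\label{eq:W}
\Pp_q\big[H\lr A\setminus W_0\big]\le\eta .
\end{equation}
We claim that $W:=W_0\cup W_0S_A$ is suitable. Let $\phi:A\to A'$ be a surjective homomorphism that is injective on $W$, and set $S_{A'}:=\phi(S_A)$.

\paragraph{Random partitions} Order the partitions of $H$ by saying that coarser ones are larger. The smallest is the partition $\bot$ into singletons, and the largest is the partition $\top$ with one block. For two laws on partitions, write $\mu\preceq\nu$ if $\mu(U)\le\nu(U)$ for every increasing set $U$. By Strassen's theorem, this amounts to the existence of an ordered coupling. All the laws that we consider are invariant under left multiplication by $H$.

Let $X$ be one of the groups $A$, $A'$ and $B$, and let $\mu$ be such a law. The \defini{$(X,\mu)$-model} has vertex set $X$ and is built from the following independent ingredients:
\begin{itemize}
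\item each edge $\{x,x\sigma\}$, with $x\in X$ and $\sigma\in S_X$, is open with probability $p$;
\item each coset $xH\subset X$ \emph{other than $H$} receives a partition of law $\mu$, transported by $h\mapsto xh$, and paths may jump within each of its blocks.
\end{itemize}
By invariance of $\mu$, the choice of the representative $x$ does not matter. Let $\Phi_X(\mu)$ be the law of the partition of $H$ given by connectivity in this model. It is again invariant, and $\mu\preceq\nu$ implies $\Phi_X(\mu)\preceq\Phi_X(\nu)$.

We define four sequences of laws. All of them start from the Dirac mass $\mathsf D_\bot$ at $k=0$, and
\begin{align}
\alpha'_{k+1}&:=\Phi_{A'}(\beta'_k), & \beta'_{k+1}&:=\Phi_B(\alpha'_k),\label{eq:recprime}\\
\alpha_{k+1}&:=(1-\delta)\,\Phi_A(\beta_k)+\delta\,\mathsf D_\top, & \beta_{k+1}&:=\Phi_B(\alpha_k).\label{eq:rec}
\end{align}

Here is their meaning. Removing the edge $H$ from the Bass--Serre tree of $\Lambda'$ leaves two components. For $X\in\{A',B\}$, the \defini{$X$-branch of depth $k$} is the set of edges of the Cayley graph that lie over a vertex of the component of $X$ at distance less than $k$ from $X$. The $X$-branch of depth $k+1$ is the disjoint union of the edges lying over $X$ and of one translate of the other branch of depth $k$ for each coset $xH\ne H$ of $X$. By Lemma~\ref{lem:tree}(i), the translate attached to $xH$ meets $X$ and the other translates only inside $xH$. By induction, $\alpha'_k$ and $\beta'_k$ are thus the laws of the partitions of $H$ induced by $p$-percolation on the two branches of depth $k$. These branches are edge-disjoint, they meet only inside $H$, and they exhaust the graph as $k$ grows.

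For $h\in H$, write $P_h(\mu,\nu)$ for the probability that $1$ and $h$ are in the same block of the join of two independent partitions of laws $\mu$ and $\nu$. This is increasing in $\mu$ and in $\nu$, and we have just seen that
\begin{equation}\label{eq:limprime}
\tau^{\Lambda'}_p(1,h)=\lim_{k\to\infty}P_h(\alpha'_k,\beta'_k).
\end{equation}

The same description applies to \eqref{eq:rec} and to the $(p,\delta)$-model on $\Lambda$. The only change is that an $A$-branch of positive depth also uses the wiring of the coset to which it is attached. No wiring is used twice, and every connection so obtained is a connection of the $(p,\delta)$-model. Lemma~\ref{lem:sprinkle} and \eqref{eq:W} therefore give, for every $k$,
\begin{gather}
P_h(\alpha_k,\beta_k)\le\tau_q^\Lambda(1,h),\label{eq:lim}\\
\Pp\big[H\text{ is connected to }A\setminus W_0\text{ in the $(A,\beta_k)$-model}\big]\le\eta.\label{eq:exit}
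\end{gather}

\paragraph{Lifting the exploration} The next lemma is the only place where $\phi$ plays a role.

\begin{lemma}\label{lem:step}
For every $k\ge0$, one has $\Phi_{A'}(\beta_k)\preceq\alpha_{k+1}$.
\end{lemma}

\begin{proof}
As $\phi$ is injective on $W$, it maps the cosets of $H$ contained in $W_0$ bijectively onto those contained in $\phi(W_0)$. Likewise, it maps the edges of the $(A,\beta_k)$-model that touch $W_0$ bijectively onto the edges of the $(A',\beta_k)$-model that touch $\phi(W_0)$. An endpoint outside $W_0$ is mapped outside $\phi(W_0)$. We may thus couple the two models so that corresponding edges have the same state and corresponding cosets have corresponding partitions.

Explore the clusters of the points of $H$ in the $(A',\beta_k)$-model. As long as the exploration stays in $\phi(W_0)$, it lifts step by step to the exploration in the $(A,\beta_k)$-model, and if it leaves $\phi(W_0)$, then the lifted one leaves $W_0$. So the two models induce the same partition of $H$, except on the event in \eqref{eq:exit}. Writing $\nu:=\Phi_A(\beta_k)$, we get that for every set $U$ of partitions,
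\[
\Phi_{A'}(\beta_k)(U)\le\nu(U)+\eta .
\]

Now let $U$ be increasing. We may assume that it is neither empty nor everything, so that $\top\in U$ and $\bot\notin U$. In the $(A,\beta_k)$-model, the coset $H$ carries no partition, and it is touched by at most $3|H|$ edges. If they are all closed, then the induced partition is $\bot$. Hence $1-\nu(U)\ge(1-p)^{3|H|}$, and
\[
\alpha_{k+1}(U)=\nu(U)+\delta\big(1-\nu(U)\big)\ge\nu(U)+\eta\ge\Phi_{A'}(\beta_k)(U).\qedhere
\]
\end{proof}

We conclude by showing that $\alpha'_k\preceq\alpha_k$ and $\beta'_k\preceq\beta_k$ for every $k$. This is clear for $k=0$. If it holds for $k$, then monotonicity and Lemma~\ref{lem:step} give
\[
\alpha'_{k+1}=\Phi_{A'}(\beta'_k)\preceq\Phi_{A'}(\beta_k)\preceq\alpha_{k+1},
\qquad
\beta'_{k+1}=\Phi_B(\alpha'_k)\preceq\Phi_B(\alpha_k)=\beta_{k+1}.
\]
Together with \eqref{eq:limprime} and \eqref{eq:lim}, this yields $\tau_p^{\Lambda'}(1,h)\le\tau_q^\Lambda(1,h)$, and Proposition~\ref{prop:lift} is proved.\qed

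\begin{rem}
The order of the choices matters. The intensity $\delta$ depends on how hard it is to connect $H$ in $\Lambda$, and the set $W$ is chosen only afterwards. Nothing depends on $A'$, which is why we were free to take $m$ as large as we wished in Section~\ref{sec:main}.
\end{rem}

\section{Proof of Proposition~\ref{prop:cycle}}\label{sec:cycle}

The Cayley graph of $(D_m,\{s,t\})$ is a cycle of length $2m$, whose edges are alternately labelled $s$ and $t$. The vertices $1$ and $\psi(z)$ are antipodal. They cut the cycle into two arcs, each of which contains $m/2$ edges labelled $s$.

Say that an edge $\{d,ds\}$ of this cycle is \defini{blocked} if all the edges of the Cayley graph of $\Lambda$ that lie over $A$ and are mapped onto $\{d,ds\}$ by $\psi$ are closed. There are at most $3K$ such edges, since each of them has an endpoint in $\psi^{-1}(\{d\})$. The edges labelled $s$ are thus blocked independently, each with probability at least $(1-p)^{3K}$. Let $\mathcal O$ be the event that at least one of the two arcs contains no blocked edge. It depends only on the edges lying over $A$, and $\Pp_p[\mathcal O]\le\kappa$.

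We claim that
\begin{equation}\label{eq:O}
\{H\lr zH\}\subset\mathcal O .
\end{equation}
Indeed, take an open path from $H$ to $zH$, and apply $\psi$ to its successive visits to $A$. By Lemma~\ref{lem:tree}(iii) and the assumptions on $\psi(S_A)$ and $\psi(H)$, two consecutive images are equal, or joined by an edge labelled $t$, or joined by an edge labelled $s$ that is not blocked. The first image belongs to $\{1,t\}$ and the last one to $\{\psi(z),\psi(z)t\}$. So $1$ and $\psi(z)$ are joined in the cycle by a walk that avoids blocked edges, which proves \eqref{eq:O}. In particular, $\tau_p^\Lambda(1,z)\le\kappa$.

Now let $g\in\langle B,z\rangle$. As $z$ is an involution that commutes with $H$, one has $zhz=h$ for $h\in H$. We can therefore write
\[
g=b_0\,z\,b_1\,z\cdots z\,b_k ,
\]
where $k\ge0$, all the $b_i$ belong to $B$, and $b_i\notin H$ for $0<i<k$. For $1\le i\le k$, set $g_i:=b_0zb_1\cdots zb_{i-1}$. In the tree $T$, the edges
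\[
g_1H,\quad g_1zH,\quad g_2H,\quad g_2zH,\quad\dots,\quad g_kH,\quad g_kzH
\]
form a path from $B$ to $gB$, which goes through the vertices $g_1A,\dots,g_kA$. This path does not backtrack, because $z\notin H$ and $b_1,\dots,b_{k-1}\notin H$. It is thus a geodesic, and the cosets $g_iA$ are distinct.

By Lemma~\ref{lem:tree}(ii), an open path from $1$ to $g$ meets both $g_iH$ and $g_izH$, for every $i$. By \eqref{eq:O}, the $k$ translates of $\mathcal O$ by $g_1,\dots,g_k$ then all occur. They depend on disjoint sets of edges, so that $\tau_p^\Lambda(1,g)\le\kappa^k$. At most $|B|^{k+1}$ elements have an expression as above with a given $k$. If $\kappa|B|<1$, we obtain
\[
\sum_{g\in\langle B,z\rangle}\tau_p^\Lambda(1,g)\le\sum_{k\ge0}|B|^{k+1}\kappa^k<\infty .
\]
The cluster of $1$ thus has almost surely finite intersection with $\langle B,z\rangle$. By invariance, so does the cluster of every element of this subgroup.\qed

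\section{Deriving the corollaries from Theorem~\ref{thm:main}}\label{sec:coro}

By Theorem~\ref{thm:main}, we have
\begin{equation}\label{eq:decay}
\forall q<1,\qquad \lim_{k\to\infty}\tau_q^{\G}(1,z_k)=0 .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{coro:answer}]
The number of ends is invariant under quasi-isometries, so $\X$ has one end. The group $\Gamma$ has one end, so it is not virtually cyclic, and it has superlinear growth. So does $\X$. By \cite{DGRSY}, every quasi-transitive graph of superlinear growth has $p_c<1$. As degrees are bounded, this holds for site percolation as well as for bond percolation.

Fix $p\in(0,1)$. We transfer \eqref{eq:decay} to $\X$ by a standard comparison. Let $f$ be a quasi-isometry from $\X$ to $\G$. For each edge $e=\{x,y\}$ of $\X$, choose a geodesic $\gamma_e$ from $f(x)$ to $f(y)$. There are constants $\ell,M\geq 1$ such that each $\gamma_e$ has length at most $\ell$, and each edge of $\G$ belongs to at most $M$ of these geodesics. Toss an independent coin of success probability $p^{1/\ell}$ for each pair made of an edge $e$ of $\X$ and an edge of $\gamma_e$. Open an edge of $\X$ if all its coins succeed, and open an edge of $\G$ if at least one of its coins succeeds. The edges of $\X$ are open independently, with probability at least $p$. Those of $\G$ are open independently, with probability at most $q:=1-(1-p^{1/\ell})^M<1$. Therefore,
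\[
\tau_p^{\X}(x,y)\le\tau_q^{\G}\big(f(x),f(y)\big).
\]
Choose $C$ and vertices $x_0,x_1,\dots$ of $\X$ such that $f(x_0)$ is within distance $C$ of $1$, and $f(x_k)$ is within distance $C$ of $z_k$ for $k\ge1$. By the Harris inequality and \eqref{eq:decay},
\[
\tau_p^{\X}(x_0,x_k)\le q^{-2C}\,\tau_q^{\G}(1,z_k)\xrightarrow[k\to\infty]{}0 .
\]

The same limit holds for site percolation. To see this, let $\Delta$ be the maximal degree of $\X$, and toss a coin of success probability $p^{1/\Delta}$ for each pair made of a vertex and an edge containing it. Open a vertex, or an edge, if all its coins succeed. Vertices are then open independently with probability at least $p$, edges are open independently with probability $p^{2/\Delta}<1$, and any edge between two open vertices is open.

Suppose now that, in either model, there is almost surely a unique infinite cluster at $p$. By quasi-transitivity, we have $\theta:=\min_x\Pp_p[x\lr\infty]>0$. The Harris inequality then shows that any two vertices are connected with probability at least $\theta^2$, a contradiction. Hence $p_u(\X)=1$. For $p\in(p_c(\X),1)$, the number of infinite clusters is neither $0$ nor $1$, so it is infinite.
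\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:ising}]
We use standard facts from \cite{Gri}. For cluster weights at least $1$, the free and wired random-cluster measures are invariant under automorphisms, satisfy the FKG inequality, and are stochastically dominated by $\Pp_p$. By \eqref{eq:decay}, the probability that they give to $\{1\lr z_k\}$ tends to $0$. The last paragraph of the previous proof then yields the first claim.

For the second one, set $p:=1-e^{-2\beta}$. The wired measure with cluster weight $2$ dominates $\Pp_{p/(2-p)}$, so $p_c(\G)<1$ implies $\beta_c<\infty$. The Edwards--Sokal coupling in finite volume gives
\[
\langle\sigma_1\sigma_{z_k}\rangle^{\mathrm{free}}_\beta\le\tau_p^{\G}(1,z_k),
\]
which tends to $0$. On the other hand, by the FKG inequality, $\sigma_1\sigma_{z_k}$ has mean at least $(\langle\sigma_1\rangle^+_\beta)^2$ under both the plus and the minus state. This bound is positive for $\beta>\beta_c$, and it passes to mixtures.
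\end{proof}

\end{document}
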